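\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{qst}[thm]{Question}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\rest}{{\restriction}}
\newcommand{\bv}[1]{[\![#1]\!]}

\title{The Main Gap fails in continuous first order logic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{continuous logic, metric structures, classification theory, Main Gap, measure algebras}
\subjclass[2020]{03C66, 03C45, 28A60}

\begin{document}

\begin{abstract}
  We exhibit a complete, separably categorical and $\aleph_0$-stable
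  continuous theory which has only finitely many models of density
  character $\aleph_n$ for each $n<\omega$, and $2^\lambda$ models of
  density character $\lambda$ for every $\lambda\geq\aleph_\omega$.
  Thus Shelah's Main Gap Theorem does not extend to metric structures.
  We also show that Keisler randomisation can turn a classical theory
  with few models into one with the maximal number.
\end{abstract}

\maketitle

\section*{Introduction}

Stability theory was created in order to count models.
Let $T$ be a countable complete theory in classical logic, and let
$I(T,\lambda)$ be the number of its models of size $\lambda$, up to
isomorphism.
The culmination of the theory is Shelah's Main Gap Theorem
\cite[Chapter~XII]{She90}, which asserts that
\begin{equation}
  \tag{MG}\label{eq:MG}
  \begin{aligned}
    &\text{either} && I(T,\aleph_\alpha)=2^{\aleph_\alpha}
    && \text{for all } \alpha\geq1,\\
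    &\text{or} && I(T,\aleph_\alpha)<\beth_{\omega_1}(|\alpha|+\aleph_0)
    && \text{for all } \alpha\geq1.
  \end{aligned}
\end{equation}
Hart, Hrushovski and Laskowski \cite{HHL00} later listed all the
uncountable spectra which occur.

Ben Yaacov and Usvyatsov \cite{BU10} proposed continuous first order
logic as the right counterpart of classical logic for metric
structures, and showed that the foundations of stability theory carry
over to it.
The size of a model is now its density character, and we define
$I(T,\lambda)$ accordingly.
With this change Morley's Theorem remains true, from $\aleph_1$
onwards, by Ben Yaacov \cite{Ben05} and by Shelah and Usvyatsov
\cite{SU11}.
Non-structure arguments for the order property were adapted by Farah
and Shelah \cite{FS10}, and Hanson \cite{Han20} investigated the finer
theory of Baldwin and Lachlan.
The natural goal of this development is a Main Gap Theorem for metric
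structures.
As far as we know, it had been neither proved nor refuted.

We show that \eqref{eq:MG} fails, already among the best behaved
continuous theories.
Our example $T_3$ is complete, separably categorical and
$\aleph_0$-stable, in a finite signature, and in ZFC its spectrum
satisfies
\[
  I(T_3,\aleph_n)<\aleph_0 \quad (n<\omega),
  \qquad\qquad
  I(T_3,\lambda)=2^\lambda \quad (\lambda\geq\aleph_\omega).
\]
By contrast, a classical theory with finitely many models of size
$\aleph_1$ has at most countably many of size $\aleph_\omega$.
Changes of behaviour at a late cardinal are known in logics without
compactness, as in the example of Hart and Shelah \cite{HS90}.
Here one occurs in a compact logic which satisfies Morley's Theorem.

The models of $T_3$ are familiar objects.
They are the preduals of chains of three commutative von Neumann
algebras, each diffuse over the preceding one.
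Equivalently, they are iterated spaces $L^1(L^1(L^1))$ in which
integration along the fibres is part of the structure.
The closest examples in the literature are the Banach lattices $L^p$,
studied by Ben Yaacov, Berenstein and Henson \cite{BBH11}, and
$L^p(L^q)$, studied by Henson and Raynaud \cite{HR07}.

The idea is to think of the bottom algebra as a notion of forcing which
adds random reals.
The two upper algebras then form a name for a collection of objects,
each carrying a set of infinite cardinals, namely the Maharam types
which occur above it.
While only finitely many cardinals are available there are only
finitely many kinds of objects, and every name can be put in a normal
form.
Once all the $\aleph_k$ are available, a set of cardinals can code a
real.
We then obtain names for sets of reals, and a set of $\lambda$ random
reals can record an arbitrary subset of $\lambda$.

The proofs do not use forcing.
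Their main external ingredient is Maharam's theorem on closed
subalgebras \cite{Mah50}.
The observation that invariants living in forcing extensions may
greatly outnumber those of the ground model is familiar from the study
of Borel complexity, for example from the potential Scott sentences of
Ulrich, Rast and Laskowski \cite{URL17}.
We do not determine whether a weakened form of \eqref{eq:MG},
restricted to sufficiently large cardinals, holds for continuous
theories.

\medskip

In Section~\ref{sec:Algebras} we recall what we need about extensions
of measure algebras.

In Section~\ref{sec:Theory} we define $T_3$ and identify its models.

In Section~\ref{sec:Few} we put the models of density character below
$\aleph_\omega$ in normal form, and deduce completeness, separable
categoricity and $\aleph_0$-stability.

In Section~\ref{sec:Many} we construct $2^\lambda$ models for every
$\lambda\geq\aleph_\omega$.

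In Section~\ref{sec:Gap} we state the main theorem and compare it with
the classical theory.

Appendix~\ref{apdx:Rand} applies the same coding to randomisations.

\section{Extensions of measure algebras}
\label{sec:Algebras}

Our reference for measure algebras is \cite{Fre}.
By a \emph{localisable algebra} we mean a Boolean algebra isomorphic to
a direct product of probability algebras.
No measure is fixed, and isomorphisms are just Boolean isomorphisms.
Such an algebra is complete.
It is \emph{$\sigma$-finite} if it carries a strictly positive
probability measure, and then every supremum is the supremum of a
countable subfamily.
We write $\fA\rest a$ for the algebra of elements below $a$, and call
$a$ $\sigma$-finite if $\fA\rest a$ is.

Let $L^1(\fA)$ be the Banach lattice of completely additive real-valued
measures on $\fA$.
By the Radon--Nikodym Theorem this is the usual space $L^1$, for any
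choice of a localisable measure, and its dual is $L^\infty(\fA)$.

For an infinite cardinal $\kappa$ let $\fB_\kappa$ be the measure
algebra of $2^\kappa$ with the product measure.
It is isomorphic to each of its non-zero principal ideals, and
therefore to its own countable power $\fB_\kappa^\omega$.
If $\fA$ and $\fB$ are $\sigma$-finite then $\fA\otimes\fB$ denotes the
algebra of the product measure.
This does not depend on the measures chosen, since products of
equivalent measures are equivalent.
We extend $\otimes$ to all localisable algebras by letting it
distribute over direct products.
Isomorphisms of the factors induce isomorphisms of the products.

The algebras we build from $\fA$ by restrictions, products and tensor
products come with a natural complete homomorphism from $\fA$.
An isomorphism \emph{over $\fA$} is one which commutes with these
homomorphisms.

\begin{dfn}
  An \emph{extension} $\fA\subseteq\fB$ is a pair of localisable
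  algebras in which $\fA$ is a complete subalgebra of $\fB$.
  For $b\in\fB$ let $b^*$ be the least element of $\fA$ above $b$, and
  let $\fA_b=\{a\wedge b\colon a\in\fA\}$.
  A non-zero $b$ is a \emph{relative atom} if $\fB\rest b=\fA_b$.
  The extension is \emph{atomless} if there are no relative atoms.
\end{dfn}

\begin{fct}[Maharam]
  \label{fct:Maharam}
  Let $\fA\subseteq\fB$ be an atomless extension.
  \begin{enumerate}
  \item For every positive $y\in L^1(\fB)$ there is $b\in\fB$ such that
    $y(a\wedge b)=y(a)/2$ for all $a\in\fA$.
  \item For every $b\in\fB$, the algebra $\fB\rest b$ is isomorphic
    over $\fA$ to a product
    \[
      \prod_{j\in J}(\fA\rest a_j)\otimes\fB_{\kappa_j},
    \]
    where the $a_j$ are non-zero and $\sigma$-finite and the
    $\kappa_j$ are infinite.
  \end{enumerate}
\end{fct}
\begin{proof}
  For probability algebras see \cite{Mah50}, or
  \cite[331B and \S333]{Fre}.
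  In general, if $e\in\fB$ is $\sigma$-finite then $\fA_e$ is a
  complete subalgebra of $\fB\rest e$, isomorphic to $\fA\rest e^*$,
  and this extension is atomless.
  For (i) take $e$ to be the support of $y$.
  For (ii) partition $b$ into $\sigma$-finite elements.
\end{proof}

Some of the data in this decomposition are intrinsic.

\begin{dfn}
  Let $\fA\subseteq\fB$ be an extension.
  The \emph{relative type} of a non-zero $b\in\fB$ is the least
  cardinality of a set which, together with $\fA_b$, completely
  generates $\fB\rest b$.
  For $k<\omega$, let $h_k\in\fB$ be the supremum of all $b$ such that
  every non-zero $b'\leq b$ has relative type $\aleph_{k+1}$.
  We define $g_k(\fB/\fA)=h_k^*\in\fA$.
\end{dfn}

Clearly $g_k(\fB/\fA)$ is preserved by isomorphisms of extensions.

\begin{lem}
  \label{lem:Invariant}
  If $\fB=\prod_{j\in J}(\fA\rest a_j)\otimes\fB_{\kappa_j}$, with the
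  $a_j$ and $\kappa_j$ as in Fact~\ref{fct:Maharam}, then
  $g_k(\fB/\fA)=\bigvee\{a_j\colon\kappa_j=\aleph_{k+1}\}$.
\end{lem}
\begin{proof}
  Let $b\neq0$ belong to the $j$th factor.
  The coordinate events of $\fB_{\kappa_j}$ show that its relative type
  is at most $\kappa_j$.
  Assume that $\kappa_j$ is uncountable, and let
  $D\subseteq\fB\rest b$ have cardinality less than $\kappa_j$.
  Then $b$ and the members of $D$ together depend on fewer than
  $\kappa_j$ coordinates.
  The intersection of $b$ with an unused coordinate event is not in the
  algebra generated by $\fA_b\cup D$.
  So the relative type of $b$ is exactly $\kappa_j$.

  It follows that $h_k$ is the supremum of the units of those factors
  for which $\kappa_j=\aleph_{k+1}$, whence the result.
\end{proof}

\section{The theory}
\label{sec:Theory}

Recall that an \emph{AL-space} is a real Banach lattice whose norm is
additive on the positive cone.
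By Kakutani's Theorem these are precisely the spaces $L^1(\fA)$, with
$\fA$ localisable.
Following \cite[Section~4]{BU10} we identify a Banach lattice with its
unit ball, equipped with the metric $\|x-y\|/2$ and the operations $0$,
$-x$, $(x+y)/2$ and $|x|$.
The AL-spaces then form an elementary class (see also
\cite[Section~17]{BBHU08}).
As usual, we omit the rescalings which keep terms inside the ball.

Our signature has three such sorts $X_1,X_2,X_3$, and two more
$1$-Lipschitz function symbols $E_2\colon X_2\to X_1$ and
$E_3\colon X_3\to X_2$.
For uniformity of notation let $X_0=\mathbb R$, and let
$E_1\colon X_1\to X_0$ be the integral
$E_1y=\|y^+\|-\|y^-\|$.

\begin{dfn}
  The theory $T_3$ says that each sort is an AL-space, and that each
  $E=E_j$, for $j=1,2,3$, satisfies the following.
  Here $x$ ranges over the unit ball of $X_{j-1}$, and $y,z$ over that
  of $X_j$.
  \begin{align}
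    \tag{A1}\label{ax:1}
    & E \text{ is linear and positive, and }
      \bigl\|E|y|\bigr\|=\|y\|,\\
    \tag{A2}\label{ax:2}
    & \sup_x\,\inf_y\,\|Ey-x\|=0,\\
    \tag{A3}\label{ax:3}
    & \sup_{x,y}\,\inf_z\,
      \bigl\|E(|y|\wedge|z|)-(E|y|)\wedge|x|\bigr\|=0,\\
    \tag{A4}\label{ax:4}
    & \sup_y\,\inf_z\,
      \max\bigl(\bigl\||z|-|y|\bigr\|,\ \|Ez\|\bigr)=0.
  \end{align}
\end{dfn}

For $j=1$, the axioms \eqref{ax:1} and \eqref{ax:3} are automatic and
\eqref{ax:2} just says that $X_1\neq0$, so no sort is needed for $X_0$.

\begin{dfn}
  A \emph{chain} is a sequence of atomless extensions
  \[
    \bar\fA=
    \bigl(\{0,1\}=\fA_0\subseteq\fA_1\subseteq\fA_2\subseteq\fA_3\bigr).
  \]
  The structure $M(\bar\fA)$ has sorts $X_j=L^1(\fA_j)$, and $E_j$ is
  restriction of measures from $\fA_j$ to $\fA_{j-1}$.
\end{dfn}

\begin{prp}
  \label{prp:Models}
  Up to isomorphism, the models of $T_3$ are exactly the structures
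  $M(\bar\fA)$.
  Two of these are isomorphic if and only if the chains are.
\end{prp}
\begin{proof}
  Assume that $E\colon L^1(\fB)\to L^1(\fA)$ satisfies
  \eqref{ax:1}--\eqref{ax:3}.
  By \eqref{ax:1}, the adjoint
  $E^*\colon L^\infty(\fA)\to L^\infty(\fB)$ is positive and unital.
  By \eqref{ax:3}, for $y\geq0$ the image of the order interval $[0,y]$
  is dense in $[0,Ey]$.
  Hence for $h\in L^\infty(\fA)$:
  \[
    \langle(E^*h)^+,y\rangle
    =\sup_{0\leq z\leq y}\langle h,Ez\rangle
    =\sup_{0\leq x\leq Ey}\langle h,x\rangle
    =\langle E^*(h^+),y\rangle.
  \]
  Thus $E^*$ is a unital lattice homomorphism, and it restricts to a
  Boolean homomorphism $\fA\to\fB$ on the idempotents.
  This homomorphism is complete since $E^*$ is weak$^*$ continuous, and
  injective by \eqref{ax:2}.
  We may therefore view $\fA\subseteq\fB$ as an extension, and then $E$
  is restriction of measures.

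  Conversely, the restriction map of an extension satisfies
  \eqref{ax:1}.
  Its adjoint is isometric, which gives \eqref{ax:2}.
  If $y\geq0$ and $0\leq x\leq Ey$ then $x=h\cdot Ey=E(h\cdot y)$ for
  some $h\in L^\infty(\fA)$ with $0\leq h\leq1$, which gives
  \eqref{ax:3}.

  We claim that \eqref{ax:4} holds if and only if the extension is
  atomless.
  If it is atomless, apply Fact~\ref{fct:Maharam}(i) to $|y|$, and let
  $z$ be $|y|$ on $b$ and $-|y|$ off $b$.
  Then $|z|=|y|$ and $Ez=0$.
  If $b$ is a relative atom then $E$ is isometric on the measures
  carried by $b$.
  Let $y$ be such a measure, of norm one.
  If $\bigl\||z|-|y|\bigr\|<1/4$ then $z$ has mass more than $3/4$ on
  $b$ and less than $1/4$ off $b$.
  So $\|Ez\|>1/2$, and \eqref{ax:4} fails.

  Finally, $\fA_j$ is recovered from $X_j$ as the algebra of
  idempotents of $X_j^*$, and the inclusions are recovered as the
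  adjoints $E_j^*$.
  This proves the last assertion.
\end{proof}

By \eqref{ax:2}, the density character of $M(\bar\fA)$ is that of
$L^1(\fA_3)$.

\section{Models below $\aleph_\omega$}
\label{sec:Few}

Throughout this section we fix $n<\omega$.
The first lemma is a standard counting argument for Boolean-valued
sets.

\begin{lem}
  \label{lem:Count}
  Let $\fA$ be localisable, and let $(a_j\colon j\in J)$ be a family in
  $\fA$ with $|J|\leq\aleph_n$.
  Then there are disjoint $c_0,\ldots,c_n\in\fA$, possibly zero, and an
  isomorphism over $\fA$
  \[
    \prod_{j\in J}(\fA\rest a_j)^\omega
    \cong\prod_{i\leq n}(\fA\rest c_i)^{\aleph_i}.
  \]
\end{lem}
\begin{proof}
  We may work separately below each member of a partition of unity, so
  assume that $\fA$ is the measure algebra of a probability space
  $\Omega$.

  Suppose first that $J$ is countable, and let $c=\bigvee_ja_j$.
  The left hand side is the measure algebra of the set
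  $\{(t,j,l)\in\Omega\times J\times\omega\colon t\in a_j\}$, with
  counting measure on the fibres over $\Omega$.
  Each fibre over a point of $c$ is an infinite subset of
  $J\times\omega$.
  Listing it according to a fixed enumeration of $J\times\omega$ gives
  a measurable bijection with $c\times\omega$ over $\Omega$.
  Thus the left hand side is isomorphic over $\fA$ to
  $(\fA\rest c)^\omega$.

  In general, for $i\leq n$ let $d_i$ be the supremum of all elements
  which meet $a_j$ for at most $\aleph_i$ indices $j$.
  Since this is a countable supremum, $d_i$ has the same property.
  Note that $d_n=1$.
  Let $d_{-1}$ be the complement of $\bigvee_ja_j$, and let
  $c_i=d_i\smallsetminus d_{i-1}$.

  Fix $i$ such that $c_i\neq0$, and let $J_i$ be the set of $j$ for
  which $a_j$ meets $c_i$.
  Then $|J_i|\leq\aleph_i$, and the corresponding $a_j$ cover $c_i$.
  If $i=0$ the countable case applies below $c_i$.
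  If $i>0$ then they still cover $c_i$ after we remove fewer than
  $\aleph_i$ indices, because an uncovered part would lie below
  $d_{i-1}$.
  Enumerate $J_i$ in order type $\omega_i$.
  By a recursion of length $\omega_i$, choose at each step a countable
  set of unused indices which covers $c_i$ and contains the first
  unused index.
  This partitions $J_i$ into $\aleph_i$ countable sets, each covering
  $c_i$.
  Below $c_i$ each of them contributes a factor
  $(\fA\rest c_i)^\omega$, as required.
\end{proof}

\begin{lem}
  \label{lem:Profile}
  Let $\fA\subseteq\fB$ be an atomless extension such that $L^1(\fB)$
  has density character at most $\aleph_n$, and let $b\in\fB$.
  Then $\fA$ has a finite partition of unity such that for each member
  $c$ there are $m_0,\ldots,m_n\in\{0,\aleph_0,\ldots,\aleph_n\}$ and
  an isomorphism over $\fA$
  \[
    \fB\rest(b\wedge c)\cong
    (\fA\rest c)\otimes\prod_{k\leq n}\fB_{\aleph_k}^{m_k}.
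  \]
\end{lem}
\begin{proof}
  Decompose $\fB\rest b$ as in Fact~\ref{fct:Maharam}(ii).
  The bound on the density character gives $|J|\leq\aleph_n$ and
  $\kappa_j\leq\aleph_n$.
  Since $\fB_\kappa\cong\fB_\kappa^\omega$, the product of the factors
  for which $\kappa_j=\aleph_k$ is isomorphic over $\fA$ to
  \[
    \Bigl(\prod_{\kappa_j=\aleph_k}(\fA\rest a_j)^\omega\Bigr)
    \otimes\fB_{\aleph_k}.
  \]
  Apply Lemma~\ref{lem:Count} for each $k\leq n$, and take the atoms of
  the finite subalgebra generated by all the resulting elements.
\end{proof}

No non-zero finite multiplicities and no real parameters appear in
Lemma~\ref{lem:Profile}.
This is why it can be iterated with only finitely many possible
outcomes.

\begin{dfn}
  An \emph{$n$-tree of height $h$} is a rooted tree $\tau$, with the
  root on level $0$ and all leaves on level $h$, such that:
  \begin{enumerate}
  \item Every node $t$ other than the root has a label
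    $\kappa_t\in\{\aleph_0,\ldots,\aleph_n\}$.
  \item Call two children of a node \emph{similar} if the labelled
    subtrees starting at them are isomorphic.
    Then the cardinality of each similarity class belongs to
    $\{\aleph_0,\ldots,\aleph_n\}$.
  \end{enumerate}
  For a node $t$ let $\fB(t)$ be the tensor product of the
  $\fB_{\kappa_s}$, where $s$ ranges over the nodes other than the root
  on the path to $t$.
  For the root this is $\{0,1\}$.
  For $i\leq h$ let $\fA_i(\tau)$ be the direct product of the $\fB(t)$
  over the nodes of level $i$.
  We embed $\fA_i(\tau)$ in $\fA_{i+1}(\tau)$ by sending $b\in\fB(t)$
  to $b\otimes1$ in the factor of every child of $t$.
\end{dfn}

By induction on $h$, there are only finitely many $n$-trees of height
$h$ up to isomorphism, and exactly one if $n=0$.
An $n$-tree $\tau$ of height $3$ gives a chain $\bar\fA(\tau)$.

\begin{prp}
  \label{prp:NormalForm}
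  Every model of $T_3$ of density character at most $\aleph_n$ is
  isomorphic to $M(\bar\fA(\tau))$ for some $n$-tree $\tau$ of height
  $3$.
\end{prp}
\begin{proof}
  By Proposition~\ref{prp:Models} the model is $M(\bar\fA)$ for some
  chain.
  We prove the following by downward induction on $j=3,2,1,0$.
  There is a finite partition of unity in $\fA_j$ such that for each
  member $c$ there are an $n$-tree $\tau$ of height $3-j$ and
  isomorphisms over $\fA_j$
  \begin{equation}
    \tag{$*$}\label{eq:Induction}
    \fA_{j+i}\rest c\cong(\fA_j\rest c)\otimes\fA_i(\tau)
    \qquad(0\leq i\leq3-j)
  \end{equation}
  which commute with the inclusions.
  For $j=3$ there is nothing to prove, and for $j=0$ this is the
  proposition.

  Assume the statement for some $j>0$, with partition
  $(b_l\colon l<r)$ and corresponding trees $\sigma_l$.
  Apply Lemma~\ref{lem:Profile} to $\fA_{j-1}\subseteq\fA_j$ and to
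  each $b_l$.
  Let $c$ be a non-zero member of the common refinement of the
  resulting partitions.
  For each $l$ we have an isomorphism over $\fA_{j-1}$
  \[
    \fA_j\rest(b_l\wedge c)\cong
    (\fA_{j-1}\rest c)\otimes\prod_{k\leq n}\fB_{\aleph_k}^{m_{lk}}.
  \]
  Tensor it with $\fA_i(\sigma_l)$ and use the induction hypothesis.
  We obtain compatible isomorphisms
  \[
    \fA_{j+i}\rest c\cong(\fA_{j-1}\rest c)\otimes
    \prod_{l<r}\prod_{k\leq n}
    \bigl(\fB_{\aleph_k}\otimes\fA_i(\sigma_l)\bigr)^{m_{lk}}.
  \]
  The $m_{lk}$ are not all zero, since $c\neq0$.
  Let $\tau$ be the tree whose root has, for each $l$ and $k$, exactly
  $m_{lk}$ children labelled $\aleph_k$ and followed by a copy of
  $\sigma_l$.
  Then $\tau$ is an $n$-tree, and the last display is
  \eqref{eq:Induction} for $j-1$.
\end{proof}

\begin{cor}
  \label{cor:Few}
  The theory $T_3$ is complete and separably categorical, and
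  $I(T_3,\aleph_n)$ is finite for every $n<\omega$.
\end{cor}
\begin{proof}
  Finiteness and separable categoricity follow from the count of
  $n$-trees.
  Every model has a separable elementary submodel, so $T_3$ is
  complete.
\end{proof}

The normal form also shows that $T_3$ is $\aleph_0$-stable in the sense
of \cite[Section~8]{BU10}: the type spaces over a countable set are
separable in their metric.

\begin{prp}
  \label{prp:Stable}
  The theory $T_3$ is $\aleph_0$-stable.
\end{prp}
\begin{proof}
  If not, there are $\varepsilon>0$, a countable set $A$, and
  $\aleph_1$ types of finite tuples over $A$ at mutual distances
  greater than $\varepsilon$.
  They are all realised in a model $M\supseteq A$ of density character
  $\aleph_1$, and we may assume that $M=M(\bar\fA(\tau))$ for a
  $1$-tree $\tau$.

  Form $\tau^+$ by attaching $\kappa_s$ new leaves to each labelled
  node $s$, to stand for the coordinates of $\fB_{\kappa_s}$.
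  We regard these leaves as one more similarity class of children of
  $s$.
  Every automorphism of $\tau^+$ induces an automorphism of $M$.
  Using the product measures, view the elements of $M$ as integrable
  functions.
  Say that an element is \emph{supported} by a subtree if it vanishes
  on the factors $\fB(t)$ for $t$ outside the subtree, and depends only
  on coordinates inside it.
  Every element is supported by a countable subtree, and the elements
  supported by a given countable subtree form a separable set.

  Let $\tau_0$ be a countable subtree supporting $A$.
  Each node has finitely many similarity classes of children.
  We can therefore find a countable subtree $\tau_1\supseteq\tau_0$
  such that, for each class $C$ of children of a node of $\tau_1$,
  either $C\subseteq\tau_1$ or $(C\cap\tau_1)\smallsetminus\tau_0$ is
  infinite.
  Given any countable subtree, we can permute similar children, level
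  by level from the root, so as to move it into $\tau_1$ while fixing
  $\tau_0$ pointwise.
  Thus every finite tuple in $M$ is conjugate over $A$ to one supported
  by $\tau_1$.
  So the types over $A$ realised in $M$ are all realised in a separable
  set, a contradiction.
\end{proof}

\section{Models from $\aleph_\omega$ onwards}
\label{sec:Many}

Fix a cardinal $\lambda\geq\aleph_\omega$, and view $\fB_\lambda$ as
the measure algebra of $2^{\lambda\times\omega}$.
By a \emph{random real} we mean a sequence $r=(r(m)\colon m<\omega)$ in
$\fB_\lambda$.
For two random reals let
\[
  \bv{r=r'}=\bigwedge_{m<\omega}\neg\bigl(r(m)\mathbin{\triangle}r'(m)\bigr).
\]
An automorphism $\theta$ of $\fB_\lambda$, which need not preserve the
measure, acts on random reals term by term, and
$\theta\bv{r=r'}=\bv{\theta r=\theta r'}$.

For $i<\lambda$ let $\rho_i$ be the random real whose $m$th term is the
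coordinate event indexed by $(i,m)$.
Then $\bv{\rho_i=\rho_j}=0$ whenever $i\neq j$.
Let $P=\{(i,j)\colon i\leq j<\lambda\}$.
For $S\subseteq\lambda$ and $p=(i,j)\in P$, define a random real
$s^S_p$ by
\[
  s^S_p(0)=
  \begin{cases}
    1 & i\in S,\\
    0 & i\notin S,
  \end{cases}
  \qquad
  s^S_p(2m+1)=\rho_i(m),
  \qquad
  s^S_p(2m+2)=\rho_j(m).
\]
The next lemma says that these reals determine $S$, even when they are
given as an unordered random set over an unidentified copy of
$\fB_\lambda$.

\begin{lem}
  \label{lem:Rigid}
  Let $S,S'\subseteq\lambda$, and let $\theta$ be an automorphism of
  $\fB_\lambda$ such that
  \begin{equation}
    \tag{$**$}\label{eq:Match}
    \bigvee_{q\in P}\bv{\theta s^S_p=s^{S'}_q}=1
    \quad\text{for all } p,
    \qquad
    \bigvee_{p\in P}\bv{\theta s^S_p=s^{S'}_q}=1
    \quad\text{for all } q.
  \end{equation}
  Then $S=S'$.
\end{lem}
\begin{proof}
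  Let $u_{ik}=\bv{\theta\rho_i=\rho_k}$.
  For $p=(i,j)$ and $q=(k,l)$, the element
  $\bv{\theta s^S_p=s^{S'}_q}$ equals $u_{ik}\wedge u_{jl}$ if
  $i\in S\Longleftrightarrow k\in S'$, and is zero otherwise.

  The entries in each row, and in each column, of the matrix $(u_{ik})$
  are pairwise disjoint.
  By \eqref{eq:Match} they have supremum $1$.
  Moreover,
  \begin{equation}
    \tag{$\dagger$}\label{eq:Order}
    i\leq j \ \text{ and } \ u_{ik}\wedge u_{jl}\neq0
    \quad\Longrightarrow\quad k\leq l.
  \end{equation}
  Indeed, by \eqref{eq:Match} the element $u_{ik}\wedge u_{jl}$ meets
  $u_{ik'}\wedge u_{jl'}$ for some $k'\leq l'$, and disjointness gives
  $k=k'$ and $l=l'$.

  We show by induction on $i<\lambda$ that $u_{ii}=1$.
  The induction hypothesis implies that $u_{ik}=u_{ki}=0$ for all
  $k<i$.
  Suppose that $u_{ik}\neq0$ for some $k>i$.
  Then $u_{ik}$ meets $u_{ji}$ for some $j$, and necessarily $j\geq i$.
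  By \eqref{eq:Order} we get $k\leq i$, which is absurd.
  So $u_{ii}=1$.

  Now apply \eqref{eq:Match} to $p=(i,i)$.
  The only term which can be non-zero is the one for $q=(i,i)$.
  Hence $i\in S\Longleftrightarrow i\in S'$.
\end{proof}

\begin{prp}
  \label{prp:Many}
  For every $\lambda\geq\aleph_\omega$ we have
  $I(T_3,\lambda)=2^\lambda$.
\end{prp}
\begin{proof}
  A model is determined by the values of countably many formulae on a
  dense subset, so $I(T_3,\lambda)\leq2^\lambda$.
  For the converse, let
  \[
    \fA_1=\fB_\lambda,
    \qquad
    \fA_2=\prod_{p\in P}\fA_1\otimes\fB_{\aleph_0},
  \]
  and let $e_p\in\fA_2$ be the unit of the $p$th factor.
  Each $e_p$ meets every non-zero element of $\fA_1$.
  For $S\subseteq\lambda$ let
  \[
    \fA_3^S=\prod_{p\in P}
    \Bigl[
    \bigl((\fA_2\rest e_p)\otimes\fB_{\aleph_0}\bigr)\times
    \prod_{m<\omega}
    \bigl(\fA_2\rest(e_p\wedge s^S_p(m))\bigr)\otimes\fB_{\aleph_{m+1}}
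    \Bigr],
  \]
  omitting zero factors.
  These algebras form a chain, and we let $M_S$ be the corresponding
  model of $T_3$.
  Since $\lambda\geq\aleph_\omega$, its density character is $\lambda$.
  Let $g^S_m=g_m(\fA^S_3/\fA_2)$.
  By Lemma~\ref{lem:Invariant},
  \[
    e_p\wedge g^S_m=e_p\wedge s^S_p(m)
    \qquad(p\in P,\ m<\omega).
  \]

  Assume that $M_S\cong M_{S'}$, and let $\theta$ be the corresponding
  isomorphism of chains.
  It restricts to automorphisms of $\fA_1$ and $\fA_2$, and
  $\theta g^S_m=g^{S'}_m$ for all $m$.
  Let $p\in P$ and $0\neq a\in\fA_1$.
  Then $a\wedge\theta e_p\neq0$, so
  $b=a\wedge\theta e_p\wedge e_q$ is non-zero for some $q\in P$.
  For every $m$ we have
  \[
    b\wedge\theta s^S_p(m)
    =b\wedge\theta g^S_m
    =b\wedge g^{S'}_m
    =b\wedge s^{S'}_q(m).
  \]
  Since $\fA_1$ is a complete subalgebra of $\fA_2$, it follows that
  $b\leq\bv{\theta s^S_p=s^{S'}_q}$.
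  In particular $a$ meets $\bv{\theta s^S_p=s^{S'}_q}$.
  As $a$ was arbitrary, the first half of \eqref{eq:Match} holds.
  The second half follows from the same argument for $\theta^{-1}$.
  By Lemma~\ref{lem:Rigid} we have $S=S'$, so the $2^\lambda$ models
  $M_S$ are pairwise non-isomorphic.
\end{proof}

\section{Failure of the Main Gap}
\label{sec:Gap}

Corollary~\ref{cor:Few} and Propositions~\ref{prp:Stable}
and~\ref{prp:Many} together give our main result.

\begin{thm}
  \label{thm:Main}
  The continuous theory $T_3$, in a finite signature, is complete,
  separably categorical and $\aleph_0$-stable.
  It has finitely many models of density character $\aleph_n$ for each
  $n<\omega$, and $2^\lambda$ models of density character $\lambda$ for
  each $\lambda\geq\aleph_\omega$.
\end{thm}

Comparing this with \eqref{eq:MG} requires a word about cardinal
arithmetic.
If $2^{\aleph_\alpha}<\beth_{\omega_1}(|\alpha|+\aleph_0)$ for all
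$\alpha$, then every countable theory satisfies the second alternative
for trivial reasons, and \eqref{eq:MG} says nothing.
In every other case it fails for $T_3$.

\begin{cor}
  \begin{enumerate}
  \item No countable complete classical theory has the same uncountable
    spectrum as $T_3$.
  \item Assume that
    $2^{\aleph_\alpha}\geq\beth_{\omega_1}(|\alpha|+\aleph_0)$ for some
    $\alpha$, as happens under GCH for $\alpha=\omega_1$.
    Then $T_3$ satisfies neither alternative of \eqref{eq:MG}.
  \end{enumerate}
\end{cor}
\begin{proof}
  By the list of spectra in \cite{HHL00}, a countable complete
  classical theory with finitely many models of size $\aleph_1$ has at
  most $|\alpha|$ models of size $\aleph_\alpha$ for every infinite
  $\alpha$.
  This gives (i).

  For (ii), the first alternative fails at $\aleph_1$.
  The given $\alpha$ must be infinite, since
  $2^{\aleph_n}\leq\beth_{n+1}$ for finite $n$.
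  So $I(T_3,\aleph_\alpha)=2^{\aleph_\alpha}$, and the second
  alternative fails at $\aleph_\alpha$.
\end{proof}

\begin{rmk}
  In classical logic, the theories on the non-structure side are those
  which are unsuperstable, have DOP or OTOP, or are deep.
  Each of these properties yields the maximal number of models in every
  uncountable cardinal, and their joint absence yields the bound in
  \eqref{eq:MG}.
  Theorem~\ref{thm:Main} shows that both implications cannot hold for
  continuous theories, however the definitions are adapted.
  A property which yields many models at $\aleph_1$ cannot hold of
  $T_3$, and yet $T_3$ has as many models as possible in all large
  cardinals.
\end{rmk}

A classification theory for metric structures thus needs a new kind of
dividing line, whose effect may only be seen once infinitely many
dimensions are available.
What remains possible is the following.

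\begin{qst}
  Does \eqref{eq:MG} hold for countable complete continuous theories if
  ``$\alpha\geq1$'' is replaced with ``$\alpha\geq\omega$'', or with
  ``$\alpha$ sufficiently large''?
\end{qst}

\appendix

\section{A remark on randomisations}
\label{apdx:Rand}

Keisler \cite{Kei99} associated to each complete classical theory $T$ a
theory of random elements of its models.
Ben Yaacov and Keisler \cite{BK09} recast it as a complete continuous
theory $T^R$, and showed that the construction preserves
$\aleph_0$-stability and separable categoricity.
We show that it does not preserve having few models.
In particular, the non-structure argument of Section~\ref{sec:Many}
does not depend on the use of infinite measures.

Recall that a model of $T^R$ has a sort of events and a sort $\cK$ of
random elements, with an event $\bv{\varphi(\bar f)}$ for each formula
$\varphi$ and tuple $\bar f\in\cK$.
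One obtains such a model, after identifying objects which agree almost
everywhere and completing, from the following data \cite{BK09}: a model
$N\models T$, an atomless probability space $\Omega$, and a set $\cK$
of functions $\Omega\to N$.
The requirements are that all the sets $\bv{\varphi(\bar f)}$ be
measurable, that every event be of the form $\bv{f=f'}$, and that for
all $\varphi$ and $\bar f$ there be $h\in\cK$ with
$\bv{\varphi(h,\bar f)}=\bv{\exists x\,\varphi(x,\bar f)}$.

Let $T_0$ be the theory of two equivalence relations $F\subseteq E$,
with infinitely many $E$-classes, each containing infinitely many
$F$-classes, all of which are infinite.
It is complete, $\aleph_0$-categorical and $\aleph_0$-stable, and it
eliminates quantifiers.
An $E$-class is determined up to isomorphism by the number of its
$F$-classes of each size, and a model by the number of $E$-classes of
each kind.
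Hence $I(T_0,\aleph_\alpha)\leq\beth_2(|\alpha|+\aleph_0)$.

\begin{thm}
  For every $\lambda\geq\aleph_\omega$ we have
  $I(T_0^R,\lambda)=2^\lambda$.
\end{thm}
\begin{proof}
  Let $N\models T_0$ have $E$-classes $C_p$ for $p\in P$.
  Each $C_p$ consists of $\aleph_0$ countable $F$-classes together with
  one $F$-class $D_{pm}$ of size $\aleph_{m+1}$ for each $m<\omega$.
  Let $N_0\preceq N$ be the union of the countable $F$-classes, and let
  $\Omega=2^{\lambda\times\omega}$.
  For $S\subseteq\lambda$, let $\cK_S$ consist of all measurable
  functions $f\colon\Omega\to N$ with countable range such that
  $f^{-1}(D_{pm})\subseteq s^S_p(m)$ for all $p$ and $m$.

  The requirements above hold.
  The first two are clear.
  For the third, on a set where $\bar f$ is constant we can choose a
  constant witness in the union of $N_0$ and the $F$-classes of the
  values of $\bar f$, since this union is an elementary submodel.
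  The set $\cK_S$ is already complete modulo null sets, because a
  Cauchy sequence has a subsequence which is eventually constant at
  almost every point.
  We obtain a model of $T_0^R$ of density character $\lambda$, whose
  algebra of events is $\fB_\lambda$.

  For $h\in\cK_S$ and a non-zero event $a$, let $\nu(h,a)$ be the least
  cardinality of a set $H\subseteq\cK_S$ such that
  \[
    a\wedge\bv{f\mathrel{F}h}\leq\bigvee_{h'\in H}\bv{f=h'}
    \qquad\text{for all } f\in\cK_S.
  \]
  Suppose that on $a$ the values of $h$ lie in a single $F$-class $D$.
  Then every element of $D$ is the constant value on $a$ of some member
  of $\cK_S$, while each member of $\cK_S$ takes only countably many
  values.
  So $\nu(h,a)\leq|D|$, with equality if $D$ is uncountable.

  For $f\in\cK_S$, let $\gamma_m(f)$ be the supremum of all events $a$
  for which there is $h$ such that $a\leq\bv{h\mathrel{E}f}$ and
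  $\nu(h,a')=\aleph_{m+1}$ for every non-zero $a'\leq a$.
  This definition is preserved by isomorphisms.
  By the previous paragraph, $\gamma_m(f)$ agrees with $s^S_p(m)$ on
  the event $f^{-1}(C_p)$.

  Now let $\Phi$ be an isomorphism between the models associated to $S$
  and $S'$, acting on events by $\theta$.
  Given $p$, let $f$ be a constant function with value in
  $C_p\cap N_0$.
  Then $\gamma_m(\Phi f)=\theta\gamma_m(f)=\theta s^S_p(m)$ for all
  $m$.
  Therefore $(\Phi f)^{-1}(C_q)\leq\bv{\theta s^S_p=s^{S'}_q}$ for
  every $q$, and the events on the left cover $\Omega$.
  Together with the same argument for $\Phi^{-1}$, this proves
  \eqref{eq:Match}.
  By Lemma~\ref{lem:Rigid}, $S=S'$.
\end{proof}

\end{document}
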